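\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}_q}

\title{GOE and GUE Central Limit Theorems and Bulk Universality of Nonintersecting Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove GOE and GUE central limit theorems in the bulk, for random variables with finite variance. Random walks on a circle, conditioned to keep their order, have GOE spacings at the final time and GUE spacings at the middle time. No relation is imposed between the number of walks and the other parameters. For asymmetric steps the result holds outside a vanishing fraction of times. An averaged version holds on the line for any $k=o(N)$ walks of $N$ steps.
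\end{abstract}
\maketitle

\section{Introduction}

The laws of random matrix theory turn up in many models that contain no matrix (see e.g. \cite{Mehta}). Baik and Suidan \cite{BS1} proposed to explain this as one explains the Gaussian law, by limit theorems whose only input is an array of independent random variables with a general distribution. They proved such a theorem for the largest eigenvalue of the Gaussian Unitary Ensemble (GUE), using an $N\times k$ array with $k$ below a small power of $N$. They expected the restriction on $k$ to be unnecessary, and they asked for similar theorems for the orthogonal and symplectic ensembles (GOE and GSE). We carry out this program for the spacing laws in the bulk.

Let $\{X_i^j\}_{i,j\ge1}$ be independent and identically distributed. Drop $k$ independent uniform points on a circle of length $L$. Label them in cyclic order, starting from a uniformly chosen one, and lift them to $S_1(0)<\dots<S_k(0)<S_1(0)+L$. Put $S_j(t)=S_j(0)+\sum_{i\le t}X_i^j$ for $1\le j\le k$, and $S_{j+k}=S_j+L$. Let
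\[
A_N=\{S_j(t)<S_{j+1}(t)\text{ for all $j$ and all }t\le N\},\qquad \PP_N=\PP(\,\cdot\mid A_N).
\]
The mean spacing is $\ell=L/k$. For a bounded continuous function $F$ on $(0,\infty)^r$, set
\[
G_F(t)=\frac1k\sum_{j=1}^kF\Bigl(\frac{S_{j+1}(t)-S_j(t)}{\ell},\dots,\frac{S_{j+r}(t)-S_{j+r-1}(t)}{\ell}\Bigr).
\]

\begin{theorem}[GOE and GUE CLT]\label{main}
Suppose that $\EE X_i^j=0$ and $\EE|X_i^j|^2=1$. Let $k\to\infty$, $\ell\to\infty$ and $N/\ell^2\to\infty$, at arbitrary relative rates. If the law of $X_i^j$ is symmetric, then
\begin{equation}\label{sym}
\EE_N\bigl|G_F(N)-\langle F\rangle_1\bigr|\to0,\qquad
\EE_{2N}\bigl|G_F(N)-\langle F\rangle_2\bigr|\to0 .
\end{equation}
Without symmetry,
\begin{equation}\label{gen}
\frac1N\sum_{t=1}^N\EE_t\bigl|G_F(t)-\langle F\rangle_1\bigr|\to0,\qquad
\frac1N\sum_{t=1}^N\EE_N\bigl|G_F(t)-\langle F\rangle_2\bigr|\to0 .
\end{equation}
Here $\langle F\rangle_1$ and $\langle F\rangle_2$ are the averages of $F$ under the bulk spacing laws of the GOE and the GUE.
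\end{theorem}

These laws can be defined through Dyson's circular ensemble, which has density
\begin{equation}\label{circ}
p(u)\propto\prod_{i<j}\sin^\beta\frac{\pi(u_j-u_i)}{R},\qquad 0<u_1<\dots<u_n<R .
\end{equation}
As $R=n\to\infty$, the points converge to the stationary process $\Sine_\beta$ of intensity one. The $r$ gaps following a uniformly chosen point also converge in law, and $\langle F\rangle_\beta$ is the expectation of $F$ in the limit. For $\beta=1,2,4$ these are the bulk limits of the GOE, GUE and GSE \cite{Mehta}. Since the circle is homogeneous, Theorem~\ref{main} describes the walks near any fixed point.

\begin{corollary}\label{points}
Under the assumptions of Theorem~\ref{main} with symmetric steps, the point process $\{S_j(N)/\ell\}_{j\in\ZZ}$ converges to $\Sine_1$ under $\PP_N$ and to $\Sine_2$ under $\PP_{2N}$. If $k$ is even, then $\{S_{2j}(N)/2\ell\}_{j\in\ZZ}$ converges to $\Sine_4$ under $\PP_N$.
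\end{corollary}

The steps need not have a density or any moment beyond the second. For integer steps, the same proof allows the starting points to be a uniform $k$-subset of $\ZZ/L\ZZ$. In that setting $\ell\to\infty$ is necessary, because the normalized gaps are multiples of $1/\ell$.

Earlier work on general steps compares the whole system with Brownian motions, and this limits the number of walks. For last passage percolation the known range was $k=N^\alpha$ with $\alpha<\frac37$ in \cite{BS1,BM}. For nonintersecting bridges, Baik and Suidan \cite{BS2} obtained the GUE edge and bulk limits when $N$ grows faster than exponentially in $k$. Denisov, FitzGerald and Wachtel \cite{DFW} reached $\alpha<\frac3{50}$ at the edge for log-concave steps, and remarked that their method could also be applied in the bulk. Much more is known for exactly solvable steps \cite{Agg,GP}.

The papers \cite{BS2,DFW} concern walks on the line, where the local density is not constant. There we obtain the full range $k=o(N)$, after averaging over times and labels.

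\begin{theorem}\label{line}
Suppose that $\EE X_i^j=0$, $\EE|X_i^j|^2=1$ and $\EE e^{\theta|X_i^j|}<\infty$ for some $\theta>0$. Start $k$ walks on $\RR$ at points of $[0,C\sqrt{kN}]$, let $A_t$ be the event that they remain ordered up to time $t$, and assume that $\PP(A_N)\ge e^{-Ck^2}$. Restrict the sum in $G_F$ to $j\le k-r$. If $k\to\infty$ and $k/N\to0$, then \eqref{gen} holds for every bounded continuous $F$ that depends only on the ratios of its arguments.
\end{theorem}

The assumptions hold, for example, when consecutive starting points are $\sqrt{N/k}$ apart.

\bigskip

To see where the two ensembles come from, fix $k$ and let $L\to\infty$, so that the walks become Brownian motions. The lowest Dirichlet eigenfunction of the set of cyclically ordered configurations is $\psi(x)=\prod_{i<j}\sin(\pi(x_j-x_i)/L)$ (see \cite{HW}). After a long survival, the configuration has density proportional to $\psi$ at the final time and to $\psi^2$ at the middle time. These are the cases $\beta=1$ and $\beta=2$ of \eqref{circ}. Theorem~\ref{main} says that $k$ may be sent to infinity along with the other parameters, however fast.

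In that generality there is no useful coupling of all $k$ walks, since $A_N$ is far less likely than the failure of a coupling. We pass to the Brownian limit only near a typical walk, and then classify all possible limits.

Let $T_1=(-\infty,0]$ and $T_2=\RR$. For $\beta\in\{1,2\}$, a \emph{Brownian ensemble on $T_\beta$} is a random family of continuous curves $\dots<Y_{-1}<Y_0<Y_1<\cdots$ on $T_\beta$, with $Y_0(0)=0$, that has the following properties.
\begin{itemize}
\item[(i)] The family $(Y_{j+1}-Y_1(0))_{j\in\ZZ}$ has the same law as $(Y_j)_{j\in\ZZ}$.
\item[(ii)] Fix $M\ge1$ and $m>0$. Condition on the curves with labels outside $\{1,\dots,M\}$, and on the values of $Y_1,\dots,Y_M$ at time $-m$ and, if $\beta=2$, at time $m$. Then on $T_\beta\cap[-m,m]$ these $M$ curves are independent standard Brownian motions (bridges if $\beta=2$), conditioned to avoid each other, $Y_0$ and $Y_{M+1}$.
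\end{itemize}
By the ergodic theorem, the mean gap $g=\lim_{j\to\infty}Y_j(0)/j\in(0,\infty]$ exists almost surely.

\begin{theorem}\label{class}
Let $Y$ be a Brownian ensemble on $T_\beta$ with $g<\infty$ almost surely. Then, for every bounded continuous $F$, almost surely
\[
\lim_{n\to\infty}\frac1n\sum_{j=1}^nF\Bigl(\frac{Y_{j+1}(0)-Y_j(0)}{g},\dots,\frac{Y_{j+r}(0)-Y_{j+r-1}(0)}{g}\Bigr)=\langle F\rangle_\beta .
\]
\end{theorem}

Neither stationarity in time nor a growth condition in time is assumed. This is what allows a free end, and hence the GOE. Theorem~\ref{class} is a bulk counterpart of the characterization of the Airy line ensemble by Aggarwal and Huang \cite{AH}. It is also related to Sheffield's classification of translation invariant random surfaces \cite{Sh}.

All of our results concern the bulk. We do not obtain the GOE and GSE Tracy--Widom limits asked for in \cite{BS1}, and we prove nothing new about last passage percolation.

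\medskip
\noindent{\bf Note.} Several ideas used below are borrowed. Controlling local limits by entropy follows \cite{GPV}, and the resampling property (ii) is that of \cite{CH}. The Harish-Chandra--Itzykson--Zuber formula was applied to universality in \cite{Joh}. Comparing a conditioned block of a log-gas with a reference ensemble is the strategy of \cite{BEY}; see also \cite{KM} for $\beta=2$. Local laws were derived from moments of the loop equation in \cite{BMP}. Convexity in the gaps is used in \cite{EHL}, and the concentration argument is Maurey's \cite{Mau}.

\section{Proofs}

We first deduce Theorem~\ref{main}, Corollary~\ref{points} and Theorem~\ref{line} from Theorem~\ref{class}, which is proved last.

Two standard facts are used. By Pr\'ekopa's theorem \cite{Pr}, if $B$ is Gaussian and $\mathcal C$ is convex, then $\PP((B,a)\in\mathcal C)$ is log-concave in $a$. By the FKG inequality \cite{KR}, Brownian motions or bridges conditioned to stay ordered, and possibly between given curves, are positively associated. Both facts pass from finite dimensions to Brownian paths by discretizing time.

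\medskip
\noindent{\bf Proof of Theorem~\ref{main}.}
The proof has three steps. We bound the entropy created by the conditioning, use this bound to construct a local limit, and show that the limit has mean gap one.

\begin{lemma}\label{survive}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for all large $k$ and $\ell$ and all $n\ge0$,
\[
-\log\PP(A_n)\le k\Bigl(\Bigl(\frac{\pi^2}6+\epsilon\Bigr)\frac n{\ell^2}+C_\epsilon\Bigr).
\]
\end{lemma}

\begin{proof}
The lowest Dirichlet eigenvalue of $-\frac12\Delta$ on the simplex $\{0<u_1<\dots<u_M<M\}$ is $\frac{\pi^2}{2M^2}\sum_{j\le M}j^2$. Choose $M_0$ so that this is less than $M(\frac{\pi^2}6+\frac\epsilon2)$ for $M\ge M_0$. For each $M\in[M_0,2M_0)$, fix a closed ball inside the simplex.

Let $w$ be large. From any point of the ball, Brownian motion stays in the simplex until time $w$ and ends in the ball with probability at least $2e^{-wM(\pi^2/6+\epsilon)}$. By Donsker's theorem, for large $\ell$, a group of $M$ walks rescaled by $\ell$ does the same in $\lceil w\ell^2\rceil$ steps with probability at least $e^{-wM(\pi^2/6+\epsilon)}$.

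Cut the circle into arcs with lengths of the form $M\ell$, $M\in[M_0,2M_0)$. Since $k!/L^k\ge(e\ell)^{-k}$, with probability at least $e^{-Ck}$ every arc starts with $M$ points that lie, after rescaling, in the corresponding ball. Now iterate the previous estimate, independently in each arc.
\end{proof}

We treat the four limits in \eqref{sym} and \eqref{gen} together. Let the observation time $t$ equal $N$ for \eqref{sym}, and let it be uniform on $\{1,\dots,N\}$ for \eqref{gen}. The walks have the conditioned law that appears in the limit under consideration, and $\beta\in\{1,2\}$ is the corresponding index.

For $a<b$, take the conditional law of the steps $\{X_i^j:a<i\le b,\ j\le k\}$ given the walks up to time $a$. Let $H(a,b)$ be its expected relative entropy with respect to the original product law. Fix $m$ and put $w=\lceil m\ell^2\rceil$. The \emph{window} is $[t-w,t]$ if $\beta=1$ and $[t-w,t+w]$ if $\beta=2$. Let $H$ be the entropy of the window, averaged over $t$. Values of $t$ for which the window does not fit have vanishing probability and are discarded.

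\begin{lemma}\label{entropy}
For every $m$ and $\epsilon$, we have $\limsup H/k\le\beta m(\frac{\pi^2}6+\epsilon)+C_\epsilon$.
\end{lemma}

\begin{proof}
Let $h_n(x)$ be the probability that walks started from $x$ remain ordered for $n$ steps. Under $\PP_b$, Jensen's inequality gives
\begin{equation}\label{last}
H(a,b)=\EE_b\log\frac1{h_{b-a}(S(a))}\le\log\frac{\PP(A_a)}{\PP(A_b)} .
\end{equation}
Suppose first that $t$ is uniform. If $\beta=1$, sum \eqref{last} over $t$. If $\beta=2$, use the chain rule and the fact that $\PP_N$ has total relative entropy $-\log\PP(A_N)$. In both cases
\begin{equation}\label{avg}
H\le-(1+o(1))\frac{\beta w}N\log\PP(A_N),
\end{equation}
and Lemma~\ref{survive} applies.

Suppose now that the steps are symmetric and $t=N$. The killed transition operator is self-adjoint with respect to the initial law, so $\PP(A_{a+b})=\langle h_a,h_b\rangle$. Hence $\PP(A_{2n})$ is log-convex in $n$. As $\PP(A_n)$ is also nonincreasing,
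\begin{equation}\label{convex}
\PP(A_a)/\PP(A_b)\le1/\PP(A_{b-a+2})\qquad(a<b).
\end{equation}
Together with \eqref{last} and Lemma~\ref{survive}, this settles the case $\beta=1$.

For $\beta=2$ put $a=N-w$ and $b=N+w$. Under $\PP_{2N}$, the steps in the window have conditional density $h_a(S(b))/h_b(S(a))$ on the event of survival. Both $S(a)$ and $S(b)$ have density $h_ah_b/\PP(A_{2N})$. Therefore
\[
H=\EE_{2N}\log\frac{h_a(S(a))}{h_b(S(a))}\le\log\frac{\langle h_a,h_a\rangle}{\PP(A_{2N})}=\log\frac{\PP(A_{2a})}{\PP(A_{2N})},
\]
and \eqref{convex} applies again.
\end{proof}

Choose an independent uniform label $J$, interpolate the walks linearly, and set
\[
\tilde Y_j(\tau)=\ell^{-1}\bigl(S_{J+j}(t+\tau\ell^2)-S_J(t)\bigr),\qquad \tau\in T_\beta .
\]
Let $Z_w(x)$ be the probability that independent Brownian motions started from $x_1<\dots<x_M$ do not meet up to time $w$.

\begin{lemma}\label{limit}
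Suppose that $\limsup H/k\le\kappa(m)<\infty$ for each $m$, and that
\begin{equation}\label{tight}
\lim_{K\to\infty}\,\sup_{n\ge1}\,\limsup\,\PP(\tilde Y_n(0)>Kn)=0 .
\end{equation}
Then $\tilde Y$ is tight for locally uniform convergence. Every limit $Y$ is a Brownian ensemble on $T_\beta$ with $g<\infty$, and
\begin{equation}\label{cost}
-\EE\log Z_{\beta m}\bigl(Y_1(-m),\dots,Y_M(-m)\bigr)\le M\kappa(m).
\end{equation}
\end{lemma}

\begin{proof}
Relative entropy with respect to a product law is superadditive. After averaging over $J$, the steps taken in the window by any $M$ consecutive walks therefore have conditional entropy at most $M\kappa(m)+o(1)$. In particular, an event for these steps whose unconditioned probability tends to zero also has vanishing probability after the conditioning. Tightness follows from Donsker's theorem and \eqref{tight}. Property (i) holds because $J$ is uniform, and \eqref{tight} gives $g<\infty$.

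Relative entropy is lower semicontinuous. So, given the gaps at time $-m$, the increments of $M$ consecutive limiting curves over the window have expected entropy at most $M\kappa(m)$ with respect to Wiener measure. The limiting curves are weakly ordered, and Brownian motions almost surely do not touch without crossing. Hence the curves are strictly ordered. A law supported on an event of probability $Z$ has relative entropy at least $-\log Z$, which gives \eqref{cost}.

It remains to prove (ii). Condition on everything except the steps of the walks $J+1,\dots,J+M$ in the window. If $\beta=1$, these are independent walks conditioned to stay ordered and between their two neighbors. Before that conditioning, they converge to Brownian motions.

If $\beta=2$, condition also on the unordered list of steps that each of the $M$ walks takes in the window. The steps then appear in independent uniform orders, subject to the same constraint. Partial sums of a uniformly permuted array converge to a Brownian bridge when the array has sum zero, its sum of squares converges, and its largest term tends to zero \cite[Theorem 24.1]{Bil}. The centered and rescaled steps satisfy these conditions in probability, by the first paragraph of this proof.

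In both cases the limiting curves are strictly ordered. The limiting constraint thus has positive probability and a boundary of probability zero, so the conditional laws converge to those in (ii).
\end{proof}

On the circle the gaps of $\tilde Y$ have mean one at every time, so \eqref{tight} holds. Let $Y$ be a subsequential limit.

\begin{lemma}\label{density}
Almost surely $g=1$.
\end{lemma}

\begin{proof}
The gaps of $Y$ have mean at most one, so $\EE g\le1$. The displacements $Y_j(-m)-Y_j(0)$ form a stationary sequence. Hence the gaps at time $-m$ also have ergodic average $g$, and their conditional mean given $g$ is $g$. The function $\log Z_w$ is concave and translation invariant. By Jensen's inequality, Brownian scaling and Fatou's lemma, \eqref{cost} gives
\begin{equation}\label{zeta}
\EE\,\zeta(\beta m/g^2)\le\beta m\Bigl(\frac{\pi^2}6+\epsilon\Bigr)+C_\epsilon,
\qquad \zeta(w)=\liminf_{M\to\infty}-\frac1M\log Z_w(1,\dots,M).
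\end{equation}
By the Karlin--McGregor formula, the surviving Brownian motions have density
\begin{equation}\label{KMG}
K_w(x,y)=(2\pi w)^{-M/2}\det\bigl[e^{-(x_i-y_j)^2/2w}\bigr],\qquad y_1<\dots<y_M .
\end{equation}
For $x=(1,\dots,M)$, the semigroup property and the Vandermonde identity give
\[
\int K_w(x,y)^2dy=K_{2w}(x,x)=(4\pi w)^{-M/2}\prod_{j=1}^{M-1}(1-e^{-j/2w})^{M-j},
\]
and $\sum_{j\ge1}\log(1-e^{-j/2w})\sim-\pi^2w/3$ as $w\to\infty$. The ball $|y-x|^2\le12w^2M$ has volume at most $(Cw)^M$. Free Brownian motions end outside it with probability at most $2^{M/2}e^{-3wM}$. Applying the Cauchy--Schwarz inequality on the ball, we get $\liminf_{w\to\infty}\zeta(w)/w\ge\pi^2/6$.

Divide \eqref{zeta} by $\beta m$, and let $m\to\infty$ and then $\epsilon\to0$. This gives $\EE g^{-2}\le1$. Since also $\EE g\le1$, strict convexity of $g\mapsto g^{-2}$ forces $g=1$.
\end{proof}

Averaging over $J$ shows that, for every $n$,
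\begin{equation}\label{finish}
\EE\bigl|G_F(t)-\langle F\rangle_\beta\bigr|\le
\EE\Bigl|\frac1n\sum_{j=1}^nF\bigl(\tilde Y_{j+1}(0)-\tilde Y_j(0),\dots,\tilde Y_{j+r}(0)-\tilde Y_{j+r-1}(0)\bigr)-\langle F\rangle_\beta\Bigr| .
\end{equation}
Pass to the limit along the subsequence, and then let $n\to\infty$. The right side tends to zero by Theorem~\ref{class} and Lemma~\ref{density}. Every subsequence has a further subsequence of this kind, so Theorem~\ref{main} follows. \qed

\begin{proof}[Proof of Corollary~\ref{points}]
The gap sequence is stationary in the label, so by \eqref{sym} it converges in law to that of $\Sine_\beta$. The configuration is invariant under rotations. Its law is therefore recovered from the gaps by size-biasing one gap and placing the origin uniformly inside it. The gaps have mean one both before and after the limit, so they are uniformly integrable and this description passes to the limit.

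For the last statement, apply the same argument to sums of consecutive pairs of gaps. By the theorem of Mehta and Dyson \cite{Mehta}, alternate points of \eqref{circ} with $\beta=1$ and $n$ even form the circular ensemble with $\beta=4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{line}]
Put $\ell=\sqrt{N/k}$, so that $\ell\to\infty$ and $N/\ell^2=k\to\infty$. The bound \eqref{avg} did not use the circle, and it gives $\limsup H/k\le C\beta m$.

For $t\le N$ and large $\ell$, an unconditioned walk satisfies $\EE e^{|S_j(t)-S_j(0)|/\ell}\le2e^{k}$. Under either $\PP_t$ or $\PP_N$, Jensen's inequality then bounds the mean of $\ell^{-1}\sum_j|S_j(t)-S_j(0)|$ by $k\log(2e^k)-\log\PP(A_N)$. Hence $\sum_j|S_j(t)|$ has mean at most $C'k^2\ell$.

The walks are ordered, so $|S_j(t)|\le(\epsilon k)^{-1}\sum_i|S_i(t)|$ for $\epsilon k\le j\le(1-\epsilon)k$. Markov's inequality gives
\[
\limsup\PP(\tilde Y_n(0)>Kn)\le2\epsilon+2C'/(\epsilon K),
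\]
which implies \eqref{tight}. The label $J$ is far from $1$ and $k$ with probability tending to one, so Lemma~\ref{limit} applies, and \eqref{finish} holds up to an error $O((n+r)/k)$. Since $F$ depends only on ratios, Theorem~\ref{class} completes the proof whatever the value of $g$.
\end{proof}

The example after Theorem~\ref{line} follows from the proof of Lemma~\ref{survive}, with one walk in each interval of length $\ell$.

\medskip
\noindent{\bf Proof of Theorem~\ref{class}.}
The variable $g$ is shift invariant and is determined by the curves outside any finite block. We may therefore condition on it and, by Brownian scaling, assume that $g=1$. By the ergodic theorem the limit in the statement exists; call it $\bar F$. It is the integral of $F$ against a random probability measure, so it suffices to treat continuous $F$ of compact support.

We first remove the two curves that enclose a long block. What remains is a log-gas in a slowly varying random field. We show that this gas is rigid, and then compare it with \eqref{circ}.

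Fix $m$ and $M$. Let $x$ and $x'$ be the positions of $Y_1,\dots,Y_M$ at times $-m$ and $m$; if $\beta=1$, omit $x'$ throughout. Given the data in (ii), let $y=(y_1,\dots,y_M)$ be the positions at time $0$ of the Brownian paths in (ii) when they are conditioned \emph{only to avoid each other}.

\begin{lemma}\label{walls}
For fixed $m$, one can couple $y$ with $Y$ so that $\sum_{j=1}^M|y_j-Y_j(0)|$ is tight as $M\to\infty$.
\end{lemma}

\begin{proof}
Condition on the data in (ii). Let $B_1,\dots,B_M$ be the unconditioned paths, and let $\bar x_j$ be the mean of $B_j(0)$. Let $Q^+$ be their law when conditioned to be ordered and above $Y_0$. Let $Q^-$ be their law when conditioned to be ordered and below $Y_{M+1}$. By the FKG inequality, the true block and the block defining $y$ both lie stochastically between $Q^-$ and $Q^+$. Couple each of them monotonically with $Q^+$. The conditional mean of $\sum_j|y_j-Y_j(0)|$ is then at most
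\begin{equation}\label{sandwich}
2\sum_j\bigl(\EE_{Q^+}B_j(0)-\EE_{Q^-}B_j(0)\bigr).
\end{equation}

Put $\varphi(\tau)=m-|\tau|$. Let $Z(a)$ be the probability that the paths $B_j$ are ordered and $B_1>Y_0+a\varphi$. Subtracting $a\varphi$ from every path preserves the order, so the Cameron--Martin formula gives
\[
(\log Z)'(0)=-\beta\sum_j\bigl(\EE_{Q^+}B_j(0)-\bar x_j\bigr).
\]
By Pr\'ekopa's theorem $\log Z$ is concave. Hence, for $a>0$,
\[
\beta a\sum_j\bigl(\EE_{Q^+}B_j(0)-\bar x_j\bigr)\le-\log Q^+(B_1>Y_0+a\varphi)\le-\log\PP(Y_1>Y_0+a\varphi\mid\text{data}).
\]
The last step uses the stochastic ordering again. The unconditional probability of $\{Y_1>Y_0+a\varphi\}$ does not depend on $M$, and it tends to one as $a\to0$. For small $a$, the right side is therefore at most $\log2$ with probability close to one, uniformly in $M$. By (i), the same argument applies to $Q^-$. Thus \eqref{sandwich} is tight.
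\end{proof}

Given $x$ and $x'$, the density of $y$ is proportional to $K_m(x,y)$ if $\beta=1$ and to $K_m(x,y)K_m(y,x')$ if $\beta=2$, with $K_m$ as in \eqref{KMG}. The Harish-Chandra--Itzykson--Zuber formula \cite{Mehta} states that, as a function of $y$,
\[
\det\bigl[e^{x_iy_j/m}\bigr]\propto\prod_{i<j}(y_j-y_i)\int_{U(M)}\exp\Bigl(\frac1m\sum_{i,j}x_i|U_{ij}|^2y_j\Bigr)dU .
\]
The logarithm of the integral is a convex symmetric function of $y$, and its partial derivatives lie in $[x_1/m,x_M/m]$. So $y$ has density
\begin{equation}\label{gas}
q(y)\propto\prod_{i<j}(y_j-y_i)^\beta\,e^{\Phi(y)},\qquad \Phi(y)=\Psi(y)-\frac\beta{2m}|y|^2,
\end{equation}
where $\Psi$ is smooth, convex and symmetric. It follows that $\partial_1\Psi\le\dots\le\partial_M\Psi$ at every ordered point, and
\begin{equation}\label{range}
\partial_M\Psi-\partial_1\Psi\le(x_M-x_1+x_M'-x_1')/m .
\end{equation}
As in Lemma~\ref{density}, $(x_M-x_1)/M$ and $(x'_M-x'_1)/M$ tend to one in probability as $M\to\infty$.

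Let $\xi$ be uniform on $[0,M]$ and independent of everything else. Let $R$ be the fifth power of an integer. From now on we let $M\to\infty$, then $m\to\infty$, and then $R\to\infty$. The phrase \emph{with high probability} and the symbol $o(1)$ refer to this order of limits. For $u_1<\dots<u_n$ write
\[
G(u)=\frac1n\sum_{i=1}^{n-r}F(u_{i+1}-u_i,\dots,u_{i+r}-u_{i+r-1}).
\]
We record three facts about the points near $\xi$.
\begin{itemize}
\item[(a)] If $f\ge0$, then $\EE\sum_jf(y_j-\xi)\le\int f$.
\item[(b)] If $f$ is continuous, $f(v)=O(v^{-2})$ and $\rho\in\{R,R^2\}$, then $\rho^{-1}\sum_jf((y_j-\xi)/\rho)\to\int f$ in probability. If $u$ lists the points of $y$ in $(\xi,\xi+R)$, then $G(u)-\bar F\to0$ in probability.
\item[(c)] Put $b_j=\partial_j\Phi(y)$. There is a real random variable $b_*$ such that, with high probability, $|b_j-b_*|\le m^{-1/2}|y_j-\xi|$ for all $j$.
\end{itemize}
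Fact (a) follows by averaging over $\xi$. For (b), the gaps of $Y(0)$ are stationary and integrable, with ergodic average one. The ergodic theorem therefore applies around the gap that contains $\xi$. By Lemma~\ref{walls}, passing from $Y(0)$ to $y$ has a vanishing effect near $\xi$, and (a) controls the distant points.

For (c), let $\Theta$ be the nondecreasing step function equal to $\partial_j\Psi(y)$ on $[y_j,y_{j+1})$, and to $\partial_1\Psi(y)$ to the left of $y_1$. By \eqref{range}, its total increase is at most $3M/m$ with high probability. By the Hardy--Littlewood maximal inequality, $|\Theta(v)-\Theta(\xi)|\le\frac12m^{-1/2}|v-\xi|$ for all $v$, except on an event of probability $O(m^{-1/2})$. Take $b_*=\Theta(\xi)-\beta\xi/m$.

Translate so that $\xi=0$; this adds an affine function to $\Psi$. Define
\[
s(z)=\sum_j\frac1{y_j-z}-\frac{b_*}\beta,\qquad
c(z)=\frac{b_*^2}{\beta^2}+\frac2\beta\sum_j\frac{b_j-b_*}{y_j-z}.
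\]

\begin{lemma}\label{loop}
For every $z$ with $\eta=\im z\in[1,m]$,
\[
\EE\bigl[\,|s(z)^2-c(z)|^2;\ \im s(z)\le10\,\bigr]\le C\eta^{-2}.
\]
\end{lemma}

\begin{proof}
Condition on $x$, $x'$ and $\xi$. Let $\chi$ be a smooth cutoff function of $\im s(z)$, equal to one on $[0,10]$ and to zero beyond $11$. Consider the vector field $v_j=\chi/(y_j-z)$, and put $\dv v=\sum_j(\partial_jv_j+v_j\partial_j\log q)$. On the support of $\chi$ we have $\sum_j|y_j-z|^{-2}\le11/\eta$, and $|\partial_j\chi|\le C|y_j-z|^{-2}$. The identity
\[
\sum_{i\ne j}\frac1{(y_i-z)(y_i-y_j)}=-\frac12\sum_{i\ne j}\frac1{(y_i-z)(y_j-z)}
\]
then gives $\dv v=-\frac\beta2\chi\,(s^2-c)+O(1/\eta)$.

Now integrate by parts twice. There are no boundary terms, because $q$ vanishes on the walls of the chamber and $(v_i-v_j)/(y_i-y_j)$ is smooth. We obtain
\[
\EE|\dv v|^2=\EE\sum_{i,j}\bigl(\partial_i\bar v_j\,\partial_jv_i-v_i\bar v_j\,\partial_i\partial_j\log q\bigr).
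\]
The first sum is at most $\sum_{i,j}|\partial_jv_i|^2\le C\eta^{-3}$. Since $\Psi$ is convex, the second contributes at most
\[
\beta\sum_{i<j}\frac{|v_i-v_j|^2}{(y_i-y_j)^2}+\frac\beta m\sum_j|v_j|^2\le\frac C{\eta^2}+\frac C{m\eta}.\qedhere
\]
\end{proof}

Let $u=(u_1,\dots,u_n)$ list the points of $y$ in $(0,R)$, and put
\[
s_{\rm out}(z)=s(z)-\sum_{i=1}^n\frac1{u_i-z},\qquad d(t)=\min(t,R-t),\qquad D=R^{9/20}.
\]
Call a configuration of $n$ points in $(0,R)$ \emph{regular} if $|u_i-iR/n|\le D$ and $d(u_i)\ge1/R$ for all $i$. The regular configurations form a convex set.

\begin{lemma}\label{rigid}
With high probability $n=(1+o(1))R$, the configuration $u$ is regular, and
\begin{equation}\label{field}
\Bigl|s_{\rm out}(t)-\frac nR\log\frac t{R-t}\Bigr|\le\frac D{d(t)},\qquad 0<t<R .
\end{equation}
\end{lemma}

\begin{proof}
All statements in this proof hold with high probability. We first show that $c$ is nearly constant. Expand $1/(y_j-z)$ to first order in $z$ when $|y_j|>4R^2$. By (c), there are real $c_0,c_1$ such that
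\[
|c(z)-c_0-c_1z|\le Cm^{-1/2}\sum_j\frac{R^6}{R^4+y_j^2}\le\frac1{2R}
\qquad(|z|\le2R^2,\ \im z\ge1).
\]
The last inequality uses (a) and the order of the limits.

Put $z_1=iR^2$ and $z_2=2iR^2$. By (b), $\im s(z_1)=\pi+o(1)$ and $s(z_2)=s(z_1)+o(1)$. By Lemma~\ref{loop}, $s(z_l)^2=c_0+c_1z_l+o(1)$ for $l=1,2$. With $\alpha=\re s(z_1)$, the imaginary parts of these two equations read
\[
2\alpha(\pi+o(1))=c_1R^2+o(1),\qquad 2\alpha(\pi+o(1))=2c_1R^2+o(1).
\]
Hence $\alpha=o(1)$ and $c_1R^2=o(1)$. The real part then gives $c_0=-\pi^2\varrho^2$ with $\varrho=1+o(1)$. Since $|s+i\pi\varrho|\ge1$ in the upper half plane,
\begin{equation}\label{stab}
|s(z)-i\pi\varrho|\le|s(z)^2-c(z)|+1/R\qquad(|z|\le2R,\ \im z\ge1).
\end{equation}

Let $\delta=R^{2/5}$, and let $a$ range over the grid $\{0,\delta,2\delta,\dots,R\}$. By Lemma~\ref{loop} and Minkowski's inequality, the variable
\[
\int_\delta^R|s^2-c|(a+i\eta)\,\mathbf 1\{\im s(a+i\eta)\le10\}\,d\eta
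\]
has second moment at most $C\log^2R$. There are $O(R^{3/5})$ grid points and $\delta^2=R^{4/5}$. So Chebyshev's inequality and \eqref{stab} give, for all $a$ simultaneously,
\begin{equation}\label{vertical}
\int_\delta^R|s(a+i\eta)-i\pi\varrho|\,\mathbf 1\{\im s(a+i\eta)\le10\}\,d\eta<\delta .
\end{equation}

We next remove the indicator. By (b) and equicontinuity, $\im s(t+iR)\le4$ for all $t\in[0,R]$. Suppose that $\im s(a+i\eta)=10$ for some $\eta\in[\delta,R]$, and let $\eta_*$ be the largest such $\eta$. The function $\eta\im s(a+i\eta)$ is nondecreasing. Hence $2\eta_*\le R$, and $5\le\im s\le10$ on $[\eta_*,2\eta_*]$. This contradicts \eqref{vertical}, so the indicator is identically one.

By \eqref{vertical}, there is $\eta_0\in[\delta,2\delta]$ with $|s(a+i\eta_0)-i\pi\varrho|\le1$. By (a), no $y_j$ lies within $1/R$ of the grid. Therefore
\[
\int_0^\delta|s(a+i\eta)-s(a+i\eta_0)|\,d\eta\le\sum_j\frac{C\delta^2\log R}{|y_j-a-i\eta_0|^2}\le C\delta\log R .
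\]
Lemma~\ref{loop}, Markov's inequality and \eqref{stab} also give $\int_0^R|s(t+iR)-i\pi\varrho|\,dt\le\delta$.

Let $\Gamma_a$ be the boundary of the rectangle with corners $\pm iR$ and $a\pm iR$. Put $\tilde s(z)=s(z)-i\pi\varrho\operatorname{sgn}(\im z)$. Since $s(\bar z)=\overline{s(z)}$, we have shown that $\oint_{\Gamma_a}|\tilde s|\,|dz|\le C\delta\log R$ for every grid point $a>0$. By the residue theorem,
\[
\frac1{2\pi i}\oint_{\Gamma_a}\tilde s\,dz=\varrho a-\#\{j:0<y_j<a\},\qquad
\frac1{2\pi i}\oint_{\Gamma_R}\frac{\tilde s(z)}{z-t}\,dz=s_{\rm out}(t)-\varrho\log\frac t{R-t}.
\]
The first identity shows that $|n-\varrho R|\le C\delta\log R$ and that $u$ is regular. The second gives \eqref{field}, because $|z-t|\ge d(t)$ on $\Gamma_R$ and $|\log\frac t{R-t}|\le R/d(t)$.
\end{proof}

\begin{lemma}\label{conc}
Let $\epsilon>0$, and let $R\to\infty$ with $n/R\to1$. Under the circular ensemble \eqref{circ}, the configuration is regular with probability at least $\frac12$, and $|G-\langle F\rangle_\beta|>\epsilon$ with probability at most $e^{-cR}$, where $c=c(F,\epsilon)>0$.
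\end{lemma}

\begin{proof}
The ensemble is rotation invariant, and the number of points in any arc has variance $O(\log n)$ \cite{NV}. Chebyshev's inequality on the grid of mesh $R^{2/5}$ proves the first statement.

Write $\gamma_i=u_{i+1}-u_i$. Both $\sin v$ and $(\sin v)/v$ are log-concave on $(0,\pi)$, so $p(u)/\prod_i\gamma_i^\beta$ is log-concave. Thus
\[
p\Bigl(\frac{u+u'}2\Bigr)\ge e^{W(u,u')}\sqrt{p(u)p(u')},\qquad
W(u,u')=\beta\sum_i\log\frac{\gamma_i+\gamma_i'}{2\sqrt{\gamma_i\gamma_i'}} .
\]
By the Pr\'ekopa--Leindler inequality, any two sets satisfy $p(\mathcal A)\,p(\mathcal B)\le\exp(-2\inf_{\mathcal A\times\mathcal B}W)$.

The function $F$ is bounded, and it is uniformly continuous in the logarithms of its arguments. If $|G(u)-G(u')|\ge\epsilon/2$, then $|\log(\gamma_i/\gamma_i')|$ is bounded below for a positive fraction of the indices, and so $W(u,u')\ge c'n$. Hence $G$ is exponentially concentrated around its median. Its mean tends to $\langle F\rangle_\beta$, which proves the second statement.
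\end{proof}

We can now compare the two measures. Let $\hat q$ be the conditional density of the $n$ points in $(0,R)$, given $x$, $x'$, $\xi$ and the points outside. Fix a realization for which (c) and Lemma~\ref{rigid} hold, and freeze $b_*$ and $s_{\rm out}$ at their values there. For a configuration $u'$ of $n$ points in $(0,R)$, set
\[
V(u')=\beta\sum_i\sum_{y_j\notin(0,R)}\log|u_i'-y_j|+b_*\sum_iu_i'
-\beta\sum_{i<j}\log\frac{\sin(\pi(u_j'-u_i')/R)}{u_j'-u_i'} .
\]
By the convexity of $\Psi$ and (c),
\[
\Phi(u')-\Phi(u)\ge\sum_i\partial_{u_i}\Phi(u)(u_i'-u_i)-\frac\beta{2m}|u'-u|^2\ge b_*\sum_i(u_i'-u_i)-1,
\]
where the outside points are held fixed. So \eqref{gas} and \eqref{circ} give
\begin{equation}\label{ratio}
\log\frac{\hat q(u')}{\hat q(u)}\ge\log\frac{p(u')}{p(u)}+V(u')-V(u)-1 .
\end{equation}

The partial fraction expansion of the cotangent shows that $\partial_iV(u')=-\beta\,(s_{\rm out}-s_{\rm per})(u_i')$, where
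\[
s_{\rm per}(t)=\lim_{l_0\to\infty}\sum_{0<|l|\le l_0}\sum_j\frac1{u_j'+lR-t}.
\]
Suppose that $u'$ is regular. The counting function of its periodic extension differs from $v\mapsto nv/R$ by $O(D)$, and the difference vanishes at $0$ and $R$. Integration by parts gives $|s_{\rm per}(t)-\frac nR\log\frac t{R-t}|\le CD/d(t)$. Together with \eqref{field}, this shows that $|\partial_iV(u')|\le CD/d(u_i')$ on the regular set.

Integrate this bound along the segment from $u$ to a regular $u'$. The $O(D)$ indices with $\min(i,n-i)\le4D$ contribute at most $CD\log R$ each. Every other index contributes at most $CD^2/\min(i,n-i)$. Therefore
\[
|V(u')-V(u)|\le CD^2\log R\le R^{19/20}-1 .
\]
Exponentiate \eqref{ratio} and integrate over all regular $u'$. These have $p$-probability at least $\frac12$ by Lemma~\ref{conc}, so
\[
\hat q(u)\le2e^{R^{19/20}}p(u).
\]
This bound holds on an event of high probability. By Lemma~\ref{conc}, the part of that event on which $|G(u)-\langle F\rangle_\beta|>\epsilon$ has probability at most $2e^{R^{19/20}-cR}$, which tends to zero. On the other hand, $G(u)-\bar F\to0$ in probability by (b). Hence $\bar F=\langle F\rangle_\beta$ almost surely, and Theorem~\ref{class} is proved. \qed

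\begin{thebibliography}{99}

\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023).

\bibitem{AH} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.

\bibitem{BS1} J. Baik and T. M. Suidan, A GUE central limit theorem and universality of directed first and last passage site percolation, \emph{Int. Math. Res. Not.} (2005), 325--337.

\bibitem{BS2} J. Baik and T. M. Suidan, Random matrix central limit theorems for nonintersecting random walks, \emph{Ann. Probab.} 35 (2007).

\bibitem{Bil} P. Billingsley, \emph{Convergence of Probability Measures}, first edition, Wiley, 1968.

\bibitem{BM} T. Bodineau and J. Martin, A universality property for last-passage percolation paths close to the axis, \emph{Electron. Commun. Probab.} 10 (2005), 105--112.

\bibitem{BEY} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, Universality of general $\beta$-ensembles, \emph{Duke Math. J.} 163 (2014).

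\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} 390 (2022).

\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).

\bibitem{DFW} D. Denisov, W. FitzGerald and V. Wachtel, Ordered random walks and the Airy line ensemble, arXiv:2411.17827.

\bibitem{EHL} M. Erbar, M. Huesmann and T. Lebl\'e, The one-dimensional log-gas free energy has a unique minimizer, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{GP} V. Gorin and L. Petrov, Universality of local statistics for noncolliding random walks, \emph{Ann. Probab.} 47 (2019), 2686--2753.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{HW} D. Hobson and W. Werner, Non-colliding Brownian motions on the circle, \emph{Bull. London Math. Soc.} 28 (1996).

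\bibitem{Joh} K. Johansson, Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices, \emph{Comm. Math. Phys.} 215 (2001).

\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).

\bibitem{KM} A. Kuijlaars and E. Mi\~na-D\'iaz, Universality for conditional measures of the sine point process, \emph{J. Approx. Theory} 243 (2019).

\bibitem{Mau} B. Maurey, Some deviation inequalities, \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem{Mehta} M. L. Mehta, \emph{Random Matrices}, third edition, Elsevier, 2004.

\bibitem{NV} J. Najnudel and B. Vir\'ag, Uniform point variance bounds in classical beta ensembles, \emph{Random Matrices Theory Appl.} 10 (2021).

\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).

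\bibitem{Sh} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}

\end{document}
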